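# Large deviations of dynamical memory in spherical spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Above the dynamical temperature $T_d$ of a mean-field glass, a typical equilibrium configuration is forgotten in a finite time, but exponentially rare ones are not. Franz and Rocchi estimated the probability of this event with replicas, using a stationary point of the effective potential as a proxy. We derive it from the Langevin dynamics itself, with proof, for all finite spherical mixtures, all temperatures and all diverging subexponential times. The rate is the minimum of an elementary function of one variable. In pure models it is strictly smaller than the replica estimate at every $T>T_d$, and near $T_d$ that estimate is too large for the potential as well. In mixed models the dominant traps are not marginal. We also prove that in pure models no initial condition is remembered above the Barrat–Burioni–Mézard temperature.

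## 1. Introduction

The relaxation of a finite glassy system depends strongly on the configuration it starts from. Near $T_d$ this dependence acts as a Gaussian random field in a cubic theory [1], and the resulting small fluctuations have been studied in detail in spherical models [2]. Franz and Rocchi [3] posed the corresponding large deviation problem: how likely is an equilibrium configuration to trap the dynamics at a finite distance above $T_d$? They computed with replicas a rate for the effective potential [4] to have a stationary point, and concluded that marginal states dominate this event whenever they exist. Both the replica saddle point and the passage from the potential to the dynamics were assumed.

Other approaches start from the Thouless–Anderson–Palmer (TAP) states. In pure models their total weight follows from [5, 6]. Ben Arous and Jagannath [7] proved, for degree at least four, that deep states trap the dynamics up to a temperature $T_{BBM}>T_d$. They left open what happens above it, and whether there are relevant states other than bands around critical points. Kim [8] recently bounded the weight of such bands above $T_d$. The dynamics started from a typical configuration or inside a prescribed state is also understood [6, 9, 10], and rare escape paths have been studied in [11]. None of these results bounds the weight of *all* trapped configurations at its true exponential order.

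In this paper we show that a trajectory whose initial condition has at least exponentially small probability spends most of its time in equilibrium around an approximate TAP solution. This gives an upper bound on the probability of trapping, which we match by constructing traps. We first define the problem, then derive the rate, and finally compare it with [3] for pure and mixed models. The proofs of the individual steps are in the Appendix.

## 2. Potential and Memory: Definitions

We write $\langle x,x'\rangle=x\cdot x'/N$ and $\|x\|^2=\langle x,x\rangle$. Configurations lie on the sphere $\|\sigma\|=1$. The Hamiltonian is centred Gaussian with covariance $Nf(\langle\sigma,\sigma'\rangle)$, where $f(x)=\sum_{k\ge2}c_kx^k$ is a nonzero polynomial with $c_k\ge0$. We set
$$U=-\beta H,\qquad \xi=\beta^2f,\qquad g(x)=x\xi'(x).$$
Let $\gamma$ be the standard Gaussian law of the couplings $J$. As in the replica computation of [3], the reference configuration $\tau$ is drawn with the annealed normalization,
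$$\mathbb P(dJ,d\tau)=e^{U(\tau)-N\xi(1)/2}\,\gamma(dJ)\,d\tau, \tag{1}$$
where $d\tau$ is the uniform probability. Fixed couplings are considered in Section 4.1. Up to a constant, the effective potential is $V(p|\tau)=-\frac TN\log\int d\sigma\,e^{U(\sigma)}\delta(\langle\sigma,\tau\rangle-p)$.

The Langevin dynamics starts from $\sigma_0=\tau$ and reads
$$d\sigma_t=b(\sigma_t)\,dt+\sqrt2\,dW_t,\qquad b(\sigma)=\nabla U(\sigma)-\big(r(\sigma)+1-\tfrac1N\big)\sigma. \tag{2}$$
Here $r(\sigma)=\langle\sigma,\nabla U(\sigma)\rangle$, and $dW_t$ is a Brownian increment projected on the tangent space. Under $\mathbb P$ this process is stationary and reversible. Let $m_t(\tau)$ be the average of $\sigma_t$ over the thermal noise. We measure memory by
$$\mathcal M_t(\tau)=\frac1t\int_0^t\|m_s(\tau)\|^2\,ds, \tag{3}$$
the mean overlap of two independent runs from $\tau$, averaged over time.

The following functions appear throughout:
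$$\begin{aligned}\phi(q)&=\frac q{1-q}-\xi'(q),&\qquad y(q)&=\frac{(1-q)\xi'(q)}q,\\ \lambda(q)&=\frac1{1-q}+(1-q)\xi''(q),&\qquad z(q)&=(1-q)\sqrt{\xi''(q)}.\end{aligned}\tag{4}$$
The replicon eigenvalue is $1-z^2=(1-q)^2\phi'$. The TAP equation at self-overlap $q$ is $\nabla U(m)=\lambda(q)m$. The temperature $T_d$ is the threshold above which $\phi>0$ on $(0,1)$. We call an overlap *stable* if it belongs to
$$\mathcal S=\{q\in[0,1):\ \phi(x)\ge\phi(q)\text{ for all }x\in(q,1)\}, \tag{5}$$
and *strictly stable* if these inequalities are strict.

## 3. Fluctuations

Define
$$G(q)=\frac12\left[\frac{\phi(q)^2}{q\,g'(q)}+1-y(q)+\log y(q)\right],\qquad I(T,a)=\min_{q\in\mathcal S,\ q\ge a}G(q). \tag{6}$$

**Main result.** *For every $f$, $T>0$ and $a\in(0,1)$, and for any times $t_N\to\infty$ with $\log t_N=o(N)$,*
$$\lim_{N\to\infty}\frac1N\log\mathbb P\big(\mathcal M_{t_N}(\tau)\ge a\big)=-I(T,a). \tag{7}$$
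*The upper bound requires only $t_N\to\infty$. For every $\epsilon>0$ there is $c>0$ such that the lower bound $-I(T,a)-\epsilon$ holds up to $t_N=e^{cN}$.*

### 3.1 Atypical trajectories

Draw $(J,\tau)$ from any law whose density with respect to $\mathbb P$ is at most $e^{MN}$, with $M$ fixed. Observe the dynamics at a time $S$ chosen uniformly in $[0,t_N]$. Along a subsequence, the function $u\mapsto\langle\sigma_S,\sigma_{S+u}\rangle$ and the number $r(\sigma_S)-\xi'(1)$ converge jointly in law. We call any pair $(C,\Delta)$ in the support of the limit law a *limit point*. The Appendix proves three facts about them.

**(A)** $C$ is nonnegative and nonincreasing, with $C(0)=1$ and $C'(0)=-1$. Its plateau $q=C(\infty)$, averaged over the limit law, is at least $\limsup E\,\mathcal M_{t_N}$ along the subsequence.

**(B)** $C$ obeys the mode-coupling equation with a shifted kernel,
$$C'(u)+C(u)+\int_0^u\big[\xi'(C(u-v))+\Delta\big]\,C'(v)\,dv=0. \tag{8}$$

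**(C)** After conditioning on an event of probability $e^{-o(N)}$, the following holds for each $\eta>0$ with probability tending to one. There is a vector $m$ such that
$$\big|\|m\|^2-q\big|\le\eta,\qquad|\langle m,\sigma_S\rangle-q|\le\eta,\qquad\|\nabla U(m)-\lambda(q)m\|\le\eta. \tag{9}$$

Equation (8) is known for dynamics inside a prescribed state [6, 10]. Here no state is assumed. An arbitrary large deviation enters through the single number $\Delta$, a non-perturbative counterpart of the random field of [1].

Letting $u\to\infty$ in (8) gives $\Delta=\phi(q)$. Since $C'\le0$ and $\xi'(C(u-v))\ge\xi'(C(u))$, equation (8) also gives $C-[\xi'(C)+\Delta](1-C)\ge0$, that is, $\phi(C(u))\ge\Delta$. The function $C$ takes every value in $(q,1]$, so $q\in\mathcal S$. This is the maximum property of mode-coupling theory [12].

### 3.2 Large fluctuations

We now need the probability of (9). Suppose $\phi'(q)\ge0$, as is the case on $\mathcal S$. The Appendix shows that an approximate TAP solution with $\|m\|^2=q$ and $\langle m,\tau\rangle=p$ exists with $\mathbb P$-probability at most $e^{-N\mathcal G(p,q)}$, up to a correction to the rate that vanishes with $\eta$. The exponent is
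$$2\mathcal G(p,q)=-1-z(q)^2-\log\frac{q-p^2}{(1-q)^2\xi'(q)}+\frac{[q\lambda(q)-g(p)]^2}{q\,g'(q)}+\frac{\xi'(p)^2}{\xi'(q)}\Big(1-\frac{p^2}q\Big). \tag{10}$$
The identities $q\lambda-g=(1-q)g'+\phi$ and $(1-q)^2g'/q=z^2+(1-q)y$ give $\mathcal G(q,q)=G(q)$.

By stationarity of $\mathbb P$, the pair $(J,\sigma_S)$ also has density at most $e^{MN}$. Hence (C) shows that (9) has $\mathbb P$-probability at least $e^{-MN-o(N)}$, and therefore
$$G(q)\le M\quad\text{for every limit point with }q>0. \tag{11}$$
Suppose that $\mathbb P(\mathcal M_{t_N}\ge a)\ge e^{-MN}$ along a subsequence, and condition on this event. By (A) some limit point has $q\ge a$, so $M\ge I(T,a)$. This proves the upper bound in (7).

For the lower bound, let $\kappa=g'/\xi'$, which equals $k$ in the pure $k$-spin model. Differentiating (6) gives
$$G'=\frac{\phi\,\Lambda}{2q\,g'},\qquad\Lambda=\phi'\,\big[2-\kappa(1-q)\big]-\phi\,\frac{\kappa'}\kappa. \tag{12}$$
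The Appendix establishes two more facts.

**(D)** Every $q$ slightly larger than the largest minimizer in (6) is strictly stable and has $\phi'(q)>0$ and $\Lambda(q)>0$.

**(E)** For such a $q$ there is $c>0$ with the following property. If $t_N\to\infty$ and $t_N\le e^{cN}$, then $\mathcal M_{t_N}=q+o(1)$ on an event of probability at least $e^{-NG(q)-o(N)}$.

The reason for (E) is that $\Lambda>0$ produces an extensive free-energy barrier around the TAP solution. Letting $q$ decrease to the minimizer completes the proof of (7).

## 4. Results

In this section $T>T_d$ and $c_2=0$. Then $G$ diverges at $q=0$, so $I(T,a)$ takes a constant value $I(T)$ for small $a$. By (11), conditionally on $\mathcal M_{t_N}\ge a$ every nonzero plateau minimizes $G$ on $\mathcal S\setminus\{0\}$.

### 4.1 Pure models

Let $f\propto x^k$ with $k\ge3$, and put $q_d=(k-2)/(k-1)$. The function $z$ is largest at $(k-2)/k$. We define $T_{RS}$ by writing this maximum as $T_{RS}/T$.

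By (12) and the proof of (D), every minimizer is at least $(k-2)/k$. In that range $z$ decreases, the stable overlaps are those with $z\le1$, and $G$ increases on them. The unique minimizer is therefore
$$q_*=\min\{q\ge(k-2)/k:\ z(q)\le1\}.$$
Using $z^2=(k-1)(1-q)y$ we obtain
$$2I(T)=\begin{cases}\dfrac{k-1}k(1-y)^2+1-y+\log y,\quad y=\dfrac1{(k-1)(1-q_*)},&T_d<T\le T_{RS},\\[3mm]\dfrac1{2y}-\dfrac y2+\log y,\quad y=\dfrac k{2(k-1)}\Big(\dfrac{T_{RS}}T\Big)^2,&T\ge T_{RS}.\end{cases} \tag{13}$$

We now compare with [3]. There the two overlaps are tied by the typical saddle-point relation $p^2=q-(1-q)^2\xi'(q)$. On this curve, their replica symmetric rate at equal temperatures and our (10) both reduce to
$$\frac{1+z(q)^2}{2g'(q)}\Big[\frac p{1-q}-\xi'(p)\Big]^2 .$$
They locate the optimum at the point $p^*$ of the curve with $q=q_*$, so their rate is $I_{FR}=\mathcal G(p^*,q_*)$. The dynamics selects $p=q$ instead.

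Set $x^*=p^{*2}/q_*=1-z(q_*)^2/(k-1)$, which satisfies $x^*\ge q_d>q_*$. Differentiating (10) with respect to $x=p^2/q$ gives
$$I_{FR}(T)-I(T)=\int_{q_*}^{x^*}\frac{[z(q_*)-z(x)]\,[1/z(q_*)-z(x)]}{2(1-x)}\,dx>0. \tag{14}$$
Trapping is thus exponentially more likely than estimated in [3] at every $T>T_d$, and the plateau is $q_*$ rather than $p^*$. For example, for $f=x^3/2$ and $\beta=3/2$ we have $q_*=1/3$ and $p^*=1/\sqrt6$, with
$$I=\tfrac7{48}-\tfrac12\log\tfrac43\approx1.99\times10^{-3},\qquad I_{FR}=\tfrac18(\beta_d-\beta)^2\approx2.21\times10^{-3}.$$

The difference is not only due to the choice of event. The Appendix proves that there is $T_1>T_d$ with the following property. For $T_d<T<T_1$ and $\epsilon>0$, there are $c>0$ and overlaps $p_1<p_2$ within $\epsilon$ of $q_*$ such that, for large $N$,
$$\mathbb P\big(V(p_1|\tau)\ge V(p_2|\tau)+c\big)\ge e^{-N[I(T)+\epsilon]}. \tag{15}$$
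In this range the secondary minimum of the potential itself has a rate strictly below $I_{FR}$.

Finally we consider a fixed typical sample. Let $-E_0$ be the ground state energy per spin and $E_{th}=2\sqrt{f''(1)}/k$. By homogeneity, a TAP solution corresponds to a critical point of $H$ on the sphere with energy per spin $-E(q)$, where
$$E(q)=\tfrac12E_{th}\big[z(q)+1/z(q)\big]. \tag{16}$$
The temperature $T_{BBM}>T_{RS}$ of [6, 7] is the one at which $E(q_*)=E_0$. For $t_N$ as in (7), the Appendix proves that, in $\gamma$-probability:

- If $T_d<T<T_{BBM}$ and $a\le q_*$, the Gibbs weight of $\{\tau:\mathcal M_{t_N}(\tau)\ge a\}$ is $e^{-NI(T)+o(N)}$.
- If $T>T_{BBM}$, then $\sup_\tau\mathcal M_{t_N}(\tau)\to0$.

Thus $T_{BBM}$ is the sharp threshold for the memory of the worst initial condition.

### 4.2 Mixed models

If at least two coefficients $c_k$ are nonzero, then $\kappa'>0$, because $q\kappa'$ is the variance of $k$ under the weights $kc_kq^k$. The proof of (D) shows that every minimizer is strictly stable and has $\Lambda\ge0$. Since $\phi>0$, equation (12) forces $\phi'>0$. The minimizer is therefore interior to $\mathcal S$ and solves $\Lambda=0$, that is,
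$$1-z(q)^2=\frac{(1-q)^2\,\phi\,\kappa'}{\kappa\,[2-\kappa(1-q)]}>0. \tag{17}$$
The dominant traps have a strictly positive replicon at every $T>T_d$. This differs from the marginal scenario proposed in [3].

### 4.3 Small fluctuations

Suppose that $y$ has a unique maximizer $q_d$. Above $T_d$ this point is stable, and $1-y\ge1-\beta^2/\beta_d^2$ with equality at $q_d$. The bound $G\ge\phi^2/2g'(1)$ on $\mathcal S$, proved in the Appendix, shows that the minimizers tend to $q_d$ as $T\downarrow T_d$. Since $2G=(1-y)^2/[z^2+(1-q)y]+1-y+\log y$, we get
$$I(T)\sim\frac{q_d}{2-q_d}\Big(1-\frac\beta{\beta_d}\Big)^2. \tag{18}$$
The curvature in $\beta$ is $1/4$ for $f=x^3/2$. For $f=(x^3+x^4)/2$ we have $q_d=(1+\sqrt{37})/12$, and the curvature is $0.543$. Both values agree with [3].

## 5. Concluding remarks

We have determined the rate at which equilibrium configurations of a spherical spin glass keep their memory, without any assumption on the nature of the traps. The result reproduces the Gaussian theory at $T_d$ and corrects the replica estimate beyond it.

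Several questions remain open. We have not treated a dynamics whose temperature differs from that of the reference configuration. For the potential, (15) is only a one-sided bound. For mixed models at fixed couplings, (7) gives only an upper bound on the Gibbs weight of the traps. Finally, loss of memory above $T_{BBM}$ is weaker than the uniform spectral gap asked for in [7].

## Appendix

### Standard tools

Constants $K$ and $c$ do not depend on $N$ and may change from line to line. Lipschitz constants refer to the norm $\|\cdot\|$.

**(T1)** Let $\Omega_N$ be the event that $|U|/N$, $\|\nabla U\|$, $\|\nabla^2U\|_{op}$ and the Lipschitz constant of $\nabla^2U$ are at most $K$ on the ball $\|x\|\le1$. For $K$ large, it fails with probability at most $e^{-(M+1)N}$ under both $\gamma$ and $\mathbb P$. This follows from the net bound on norms of Gaussian tensors and the Cauchy–Schwarz inequality. We work on $\Omega_N$ throughout.

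**(T2)** On $\Omega_N$ the diffusion has Bakry–Émery curvature at least $-K$. The gradient, local log-Sobolev and Harnack inequalities [13] then give the following for fixed $u$. The map $m_u$ is Lipschitz, uniformly in $N$. Given $\sigma_0$, a Lipschitz function of $\sigma_u$ deviates by $\epsilon$ from its mean with probability at most $2e^{-c\epsilon^2N}$. The law of $\sigma_2$ has density at most $e^{KN}$.

**(T3)** Consider a spherical model of covariance $N\tilde\xi$ at unit temperature, where $\tilde\xi$ is any polynomial with nonnegative coefficients. By the Crisanti–Sommers formula [14], $\lim N^{-1}\log Z$ is at most
$$\tfrac12\Big[\tilde\xi(1)-\tilde\xi(v)+\frac v{1-v}+\log(1-v)\Big]\qquad\text{for every }v\in[0,1).$$
Equality holds at $v=0$ if $\tilde\xi'(v)\le v/(1-v)$ on $[0,1)$. Deviations from the limit have exponentially small probability.

### Time reversal

We prove (A). Observing a slow process at a random time is also the starting point of [15], and combining the two directions of time goes back to [16].

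Let $\psi(\sigma',\sigma)$ be uniformly Lipschitz in $\sigma'$, possibly depending on $J$, and put $\psi_u(\sigma)=E_\sigma\psi(\sigma_u,\sigma)$. Let $\mathcal E_t$ be the event that $\Omega_N$ holds and $|\psi(\sigma_{t-u},\sigma_t)-\psi_u(\sigma_t)|>\epsilon$.

Under $\mathbb P$ the reversed process is again the Langevin process. By (T2) and the Markov property, any $j$ of the events $\mathcal E_{t+u},\dots,\mathcal E_{t+nu}$ occur together with probability at most $(2e^{-c\epsilon^2N})^j$. Fix $j>M/c\epsilon^2$. Under the tilted law, the expected number of these $n$ events that occur is then at most $j+o(1)$, uniformly in $t$. Averaging over $t\in[0,t_N]$ gives $\limsup\mathrm{Prob}(\mathcal E_S)\le j/n$, and $n$ is arbitrary.

Move the origin of time to $S$, and write $\simeq$ when a difference tends to zero in probability. We have shown, for fixed $t$ and $u$,
$$\psi(\sigma_{t\pm u},\sigma_t)\simeq\psi_u(\sigma_t). \tag{19}$$
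The plus sign follows directly from (T2), and in that case $\psi$ may also depend on the past.

In particular, a Lipschitz observable has asymptotically the same value at any two fixed times: apply (19) at their midpoint. We use this for
$$C_N(u)=\langle\sigma,m_u(\sigma)\rangle,\qquad d_N(u)=\langle b(\sigma),m_u(\sigma)\rangle,\qquad r(\sigma),$$
evaluated at $\sigma=\sigma_0$. They are bounded and uniformly Lipschitz in $u$, so they converge in law along a subsequence.

Fix a point $(C,d,r)$ in the support of the limit. Condition $(J,\sigma_0)$ on neighbourhoods of this point that shrink so slowly that their probability is $e^{-o(N)}$ and the relations $\simeq$ are preserved. The evolution after time zero is still (2), and $(C,d,r)$ is now deterministic. Extending $C$ and $d$ evenly, (19) gives
$$\langle\sigma_t,\sigma_s\rangle\simeq C(t-s),\qquad\langle\sigma_t,b(\sigma_s)\rangle\simeq d(t-s),\qquad r(\sigma_t)\simeq r. \tag{20}$$
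These relations are locally uniform in time by Kolmogorov's criterion, since increments of $\sigma$ and $W$ over a time $h\le1$ have fourth moment at most $Kh^2$.

Pair (2) with $\sigma_t$. Noise later than $t$ is asymptotically orthogonal to $\sigma_t$, so $C'=d$ on $[0,\infty)$ and $C'(0)=-1$. For earlier noise the same pairing gives the fluctuation–dissipation relation
$$\tfrac1{\sqrt2}\langle\sigma_t,W_s-W_0\rangle\simeq\int_0^sR(t-v)\,dv,\qquad R(u)=-C'(u)\mathbf 1_{u>0}. \tag{21}$$

Using (19) forward and then backward,
$$C(u+v)\simeq\langle\sigma_{-u},\sigma_v\rangle\simeq\langle m_u(\sigma_0),m_v(\sigma_0)\rangle.$$
Hence $C\ge0$ and $2C(u+v)\le C(2u)+C(2v)$. Being bounded and convex on $[0,\infty)$, $C$ is nonincreasing.

Finally, before the shift and the conditioning, Jensen's inequality gives $E\|m_{S+u}(\tau)\|^2\le E\|m_u(\sigma_S)\|^2$. The left side is $E\,\mathcal M_{t_N}+o(1)$ and the right side tends to $E\,C(2u)$. Letting $u\to\infty$ proves (A).

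### The couplings given the trajectory

We prove (B) and (C). Write $U(x)=J\cdot\Psi(x)$ and let $A(x)$ be the Jacobian of $\Psi$, so that $\nabla U=A^{\mathsf T}J$. Differentiating the covariance gives
$$\begin{aligned}A(x)^{\mathsf T}\Psi(x')&=\xi'(\langle x,x'\rangle)\,x',\\ A(x)^{\mathsf T}A(x')w&=\xi'(\langle x,x'\rangle)\,w+\xi''(\langle x,x'\rangle)\,\langle x,w\rangle\,x'.\end{aligned} \tag{22}$$

Fix $L\ge u>0$ and consider the window $[0,L+u]$. Put $A_s=A(\sigma_s)$, and let $P_s$ be the tangent projector. Under $\mathbb P$, given $\sigma_0$, the vector $J$ has mean $\Psi(\sigma_0)$ and identity covariance. As in [17], the Girsanov likelihood of the path,
$$\exp\Big[\tfrac12\int J\cdot A_sP_s\,d\sigma_s-\tfrac14\int|P_sA_s^{\mathsf T}J|^2ds\Big],$$
is Gaussian in $J$. Given the path, $J$ thus has precision matrix $1+\frac12\int A_sP_sA_s^{\mathsf T}ds$. Multiplying the deviation of $J$ from its conditional mean by this matrix, we obtain
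$$X=J-\Psi(\sigma_0)-\tfrac1{\sqrt2}\int A_s\,dW_s. \tag{23}$$
Given the path, $X$ is therefore centred Gaussian with covariance at most $\Pi=1+\frac12\int A_sA_s^{\mathsf T}ds$.

Let $\Theta$ be a path-dependent matrix with at most $N$ columns. A chi-square bound gives
$$|\Theta^{\mathsf T}X|^2/N\le K\,\|\Theta^{\mathsf T}\Pi\Theta\|_{op} \tag{24}$$
outside an event of $\mathbb P$-probability $e^{-(M+1)N}$. Hence (24) also holds with probability tending to one under the tilted law. We apply it to
$$\Theta_1=\frac1{L\sqrt N}\int_u^{L+u}A_t(\sigma_{t-u}-\sigma_t)\,dt,\qquad\Theta_2=\frac1L\int_u^{L+u}\big[A_t-A(\bar\sigma_t)\big]dt,$$
where $\bar\sigma_t=u^{-1}\int_{t-u}^t\sigma_v\,dv$. Below, $N\to\infty$ first, and the constants in $O(\cdot)$ may depend on $u$.

We first show that the right side of (24) is small. Let $x$ be any $\sigma_s$ or $\bar\sigma_s$. By (A), the limit of $t\mapsto\langle x,\sigma_t\rangle$ has total variation at most 2. For a function $h$ of bounded variation and $0\le v\le u$,
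$$\int|h(t)-h(t-v)|\,dt\le u\,\mathrm{TV}(h),\qquad\Big\|\int_u^{L+u}h(t)(\sigma_t-\sigma_{t-v})\,dt\Big\|\le u\,[\mathrm{TV}(h)+2\sup|h|].$$
By (22), each term of $A(x)^{\mathsf T}\Theta_i$ is controlled by one of these two bounds divided by $L$. So $\|A(x)^{\mathsf T}\Theta_i\|_{op}=O(1/L)$, and likewise $|\Theta_i^{\mathsf T}\Psi(\sigma_0)|/\sqrt N=O(1/L)$. Both $\Theta_i^{\mathsf T}\Theta_i$ and $\int\Theta_i^{\mathsf T}A_sA_s^{\mathsf T}\Theta_i\,ds$ are then $O(1/L)$. From (23) and (24),
$$\frac1{\sqrt N}\Big|\Theta_i^{\mathsf T}J-\tfrac1{\sqrt2}\Theta_i^{\mathsf T}\!\int A_s\,dW_s\Big|=O(L^{-1/2}). \tag{25}$$

We next evaluate the stochastic term. By the Itô isometry, replacing $\int A_s\,dW_s$ by a Riemann sum of mesh $h$ has mean square error at most $KNLh$. We may therefore use (20)–(22) term by term:
$$\tfrac1{\sqrt2}A_t^{\mathsf T}\!\int A_s\,dW_s\simeq\tfrac1{\sqrt2}\int\xi'(C(t-s))\,dW_s+\int\xi''(C(t-s))R(t-s)\,\sigma_s\,ds. \tag{26}$$
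The same formula holds for $A(\bar\sigma_t)$, with $C$ and $R$ replaced by their running averages $\bar C$ and $\bar R$ over an interval of length $u$.

Take $i=1$ and let $L\to\infty$. By (20), $\Theta_1^{\mathsf T}J/\sqrt N$ tends to $C'(u)+(1+r)C(u)-r$. Since $R$ is integrable, (21), (25) and (26) show that this equals
$$\int_0^\infty\Big\{\xi'(C(v))\,[R(v-u)-R(v)]+\xi''(C(v))R(v)\,[C(v-u)-C(v)]\Big\}dv.$$
Integration by parts turns this into $-\xi'(1)[1-C(u)]-\int_0^u\xi'(C(v))\,C'(u-v)\,dv$. With $\Delta=r-\xi'(1)$ we obtain (8).

Take now $i=2$ and put $m=L^{-1}\int_u^{L+u}\sigma_t\,dt$. The $dW$ terms of (26) combine into an integral with deterministic integrand $O(1/L)$, whose norm is $O(L^{-1/2})$. As $L\to\infty$, the other terms give $m$ times
$$\int_0^\infty\big[\xi''(C)R-\xi''(\bar C)\bar R\big]dv\ \xrightarrow[u\to\infty]{}\ \xi'(1)-\xi'(q)-(1-q)\xi''(q).$$
Here we used that $\bar C\to q$ uniformly and $\int\bar R=1-q$.

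On the other side, averaging (2) in time gives $L^{-1}\int\nabla U(\sigma_t)\,dt=(1+r)m+O(L^{-1/2})$. By (20), $\|\bar\sigma_t-m\|\to0$ in the same limits, while $\|m\|^2$ and $\langle m,\sigma_0\rangle$ tend to $q$. So $\Theta_2^{\mathsf T}J$ is asymptotically $(1+r)m-\nabla U(m)$. Since $r=\xi'(1)+\phi(q)$, we find up to an arbitrarily small error
$$\nabla U(m)=\big[1+\phi(q)+\xi'(q)+(1-q)\xi''(q)\big]m=\lambda(q)m.$$
This proves (C).

### Counting approximate solutions

We derive (10) by a regularized Kac–Rice argument [18]; approximate critical points are treated in a related way in [19]. Fix $\tau$ and $\lambda=\lambda(q)$. Let $\varphi_\epsilon$ be the centred Gaussian density on $\mathbb R^N$ with variance $\epsilon^2$ per coordinate, and set
$$D(x)=\big[(\nabla^2U(x)-\lambda)^2+\delta\big]^{1/2},\qquad Y=\int\varphi_\epsilon(\nabla U(x)-\lambda x)\det D(x)\,dx.$$
The integral runs over those $x$ for which $\|x\|^2$ and $\langle x,\tau\rangle$ are within $K_\delta\epsilon$ of $q$ and $p$.

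Suppose that $m$ is an approximate solution with tolerance $\eta=\epsilon^2$. Substitute $x=m+\epsilon D(m)^{-1}w$ with $\|w\|\le2$. By (T1) and Weyl's inequality,
$$\|\nabla U(x)-\lambda x\|\le\epsilon\|w\|+K_\delta\epsilon^2,\qquad\det D(x)\ge e^{-K_\delta\epsilon N}\det D(m).$$
Hence $Y\ge\frac12e^{-K_\delta\epsilon N}$. By Markov's inequality it suffices to bound $\mathbb E[Y;\Omega_N]$, letting $\epsilon\to0$ and then $\delta\to0$. There are three contributions to its exponent.

The volume contributes $\frac12\log[2\pi e(q-p^2)]$.

The gradient has mean $\xi'(p)\tau$, variance $g'(q)$ along $x$, and variance $\xi'(q)$ in the other directions. Its density contributes
$$-\tfrac12\log[2\pi\xi'(q)]-\frac{[q\lambda-g(p)]^2}{2qg'(q)}-\frac{\xi'(p)^2}{2\xi'(q)}\Big(1-\frac{p^2}q\Big).$$

On $\{x,\tau\}^\perp$ the Hessian is a GOE matrix with spectral edge $2\sqrt{\xi''(q)}$, independent of the gradient. By interlacing, the two omitted directions change $\det D$ by a bounded factor on $\Omega_N$. The regularized log-determinant is a Lipschitz linear statistic, so Gaussian concentration allows us to evaluate its exponential moments with the semicircle law. Since $\lambda=\sqrt{\xi''}(z+1/z)$ with $z\le1$, the contribution is $-\log(1-q)+z^2/2$.

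The three terms add up to $-\mathcal G(p,q)$.

### Properties of $G$

We prove (D). Let $q\in\mathcal S$ with $q>0$, and put $\Delta=\phi(q)$. The substitution $v=\Delta(1-w)/w$ shows that $2G(q)=\Delta^2\Gamma(q)$, where
$$\Gamma(x)=\frac1{xg'(x)}-\int_x^1\frac{dw}{w^2\,[w/(1-w)-\Delta]}.$$
For $x\ge q$, stability gives $x/(1-x)-\Delta\ge\xi'(x)$, with equality at finitely many points. The Cauchy–Schwarz inequality gives $xg\,(xg')'\ge(xg')^2$. Therefore
$$\Gamma'(x)\le-\frac{(xg')'}{(xg')^2}+\frac1{xg}\le0,$$
and $\Gamma$ is strictly decreasing on $[q,1]$.

This has two consequences. First, $G\ge\phi^2/2g'(1)\ge0$ on $\mathcal S$. Second, if $q'>q$ and $\phi(q')=\phi(q)$, then $q'\in\mathcal S$ and $G(q')\le G(q)$, strictly if $\Delta\neq0$. So the largest minimizer $q_0$ is strictly stable, and for $T>T_d$ every minimizer is.

Moreover $\phi(q_0)\ge0$. Otherwise the largest zero of $\phi$ would be a larger stable point with $G=0$. By analyticity, the points just to the right of $q_0$ are strictly stable and have $\phi>0$, $\phi'>0$ and $G'>0$. Equation (12) then gives $\Lambda>0$. For $T>T_d$ the same holds to the right of every minimizer.

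### Construction of the traps

We prove (E), using bands around critical points as in [7, 20] and planted conditional laws as in [21]. Fix $m$ with $\|m\|^2=q$. Let $\mathbb Q$ be the law $\gamma$ tilted by $e^{U(m)}$ and conditioned on $\nabla U(m)=\lambda m$. For $\langle\tau,m\rangle=q$, define $\mathbb Q_\tau$ in the same way with the tilt $e^{U(\tau)}$. Put
$$s=\langle\sigma,m\rangle,\qquad p=\langle\sigma,\tau\rangle,\qquad x=\frac{s^2}q,\qquad\alpha=\frac{\lambda-\xi'(q)}{g'(q)}.$$
By Gaussian regression, $U(\sigma)/N$ has mean $\xi(s)+\alpha g(s)$ under $\mathbb Q$. Under $\mathbb Q_\tau$ it has mean
$$\mu(s,p)=\xi(p)+\alpha g(s)-(p-s)\xi'(s).$$
Under both laws, the covariance of $U$ at fixed $s$ is $N[\xi(v)-v\,\xi'(s)^2/\xi'(q)]$ plus a constant, where $v=\langle\sigma,\sigma'\rangle$.

*The barrier.* Under $\mathbb Q$ the value $U(sm/q)/N$ concentrates. Applying Markov's inequality to the integral of $e^{U(\sigma)-U(sm/q)}$, the Boltzmann weight at latitude $s$ is at most $e^{NF(s)+o(N)}$, where
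$$\begin{aligned}F(s)&=[\xi(s)+\alpha g(s)]+\Phi(x)+\frac{1-x}2\Big[\xi'(x)-\frac{\xi'(s)^2}{\xi'(q)}\Big],\\ 2\Phi(x)&=\log(1-x)+\xi(1)-\xi(x)-(1-x)\xi'(x).\end{aligned} \tag{27}$$
At $s=q$ this bound is attained by (T3), because stability of $q$ reads
$$(1-q)\big[\xi'(q+(1-q)v)-\xi'(q)\big]\le\frac v{1-v}.$$

At $s=q$ the three terms of $F$ have first derivatives $\lambda$, $-\lambda$ and $0$. Their second derivatives are
$$\frac{(\kappa-1)\lambda}q+\alpha\kappa'\xi',\qquad-\frac\lambda q-2\lambda',\qquad\frac{(1-q)\kappa'\xi'}q .$$
Using $\alpha q=1-q+\phi/g'$ and $q\lambda'=q\phi'+(1-q)[\kappa'\xi'+(\kappa-2)\xi'']$, they add up to
$$F''(q)=-\Lambda(q)/q<0. \tag{28}$$

*Typical points of the band.* On the latitude $s=q$, the $\mathbb Q$-expectation of $e^{U(\tau)-U(m)}$ on an event is proportional to the $\mathbb Q_\tau$-probability of that event. So a property of $\tau$ that fails with exponentially small $\mathbb Q_\tau$-probability fails on an exponentially small fraction of the weight. For Lipschitz observables this extends to nearby latitudes. Under $\mathbb Q_\tau$, the variable $r(\tau)$ is Gaussian with variance $O(1/N)$ and mean
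$$(s\partial_s+p\partial_p)\mu\,\big|_{(q,1)}=\xi'(1)+\phi(q).$$

Let $B(m)=\{|s-q|\le\epsilon\}$, and let $Z(B)$ be its Boltzmann weight. Call a point $m$ with $\|m\|^2=q$ and $\nabla U(m)=\tilde\lambda m$ *good* if $\Omega_N$ holds and:

1. The Hessian of $U$ on the sphere through $m$ is at most $-c$.
2. $Z(B)\ge e^{U(m)+N[\Phi(q)-\eta]}$.
3. The shell $\epsilon/2\le|s-q|\le\epsilon$ has weight at most $e^{-2cN}Z(B)$.
4. All but a fraction $\eta$ of $Z(B)$ lies on points with $|s-q|\le\eta$ and $|r-\xi'(1)-\phi(q)|\le\eta$.

Choose $\epsilon$ and $c$ small, depending on $q$ but not on $\eta$. For each $\eta>0$, the point $m$ is good outside an event of exponentially small $\mathbb Q$-probability. Property 1 holds because $\lambda>2\sqrt{\xi''(q)}$, and the others follow from the estimates above. The same is true if we condition on a value $\tilde\lambda$ close enough to $\lambda$. We let $\eta$ and the allowed window for $\tilde\lambda$ shrink slowly with $N$.

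*Total weight.* Let $\rho(J,\tau)$ be the number of good $m$ with $\tau\in B(m)$. By property 2,
$$\mathbb E\rho\ge e^{N[\Phi(q)-\xi(1)/2]-o(N)}\,E_\gamma\sum_{m\ \rm good}e^{U(m)}.$$
The Kac–Rice formula gives the last expectation the exponent
$$\frac{\xi(q)}2+\frac12\log\frac{eq}{\xi'(q)}-\frac{[q\lambda-g(q)]^2}{2qg'(q)}-\log(1-q)+\frac{z^2}2.$$
Comparison with (10) yields $\mathbb E\rho\ge e^{-NG(q)-o(N)}$. By property 1 and (T1), distinct good points are separated by a distance $c'>0$. In particular $\rho\le e^{KN}$.

*Confinement.* Sample $(J,\tau,m)$ by weighting $\mathbb P$ with $\rho$ and choosing uniformly among the good points whose band contains $\tau$. Given $(J,m)$, the configuration $\tau$ has the Gibbs law on $B(m)$. So $\sigma_t$ has density at most $e^U/Z(B)$ at all times.

Let $\chi(s)$ be a smooth cutoff, equal to $0$ for $|s-q|\le\epsilon/2$ and to $1$ outside $B$. The generator applied to $\chi$ is bounded and supported on the shell. By Dynkin's formula, the probability of leaving $B$ before time $t$ is at most $(1+Kt)e^{-2cN}$. For $t_N\le e^{cN}$, property 4 then gives
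$$\langle\sigma_S,m\rangle\simeq q,\qquad r(\sigma_S)\simeq\xi'(1)+\phi(q).$$

*No overcounting.* Section 3.1 applies to the density $\rho/\mathbb E\rho$. Every limit point has $\Delta=\phi(q)$, so by strict stability its plateau is at most $q$. By (A), $\limsup E\|m_S(\tau)\|^2\le q$. Since $E\langle m_S(\tau),m\rangle\to q$, we conclude that
$$\frac1{t_N}\int_0^{t_N}\|m_t(\tau)-m\|^2dt\simeq0. \tag{29}$$
By separation, for each $(J,\tau)$ at most one good $m$ makes this integral small. The $\mathbb P$-probability that such an $m$ exists is therefore $(1-o(1))\,\mathbb E\rho$. This proves (E).

### Fixed couplings

Consider a pure model with $T>T_d$. By (T3), the partition function is $e^{N\xi(1)/2+o(N)}$. Markov's inequality and (7) then bound the Gibbs weight of $\mathcal A_N=\{\mathcal M_{t_N}\ge a\}$ from above.

For the lower bound, let $T<T_{BBM}$ and take $q$ slightly above $q_*$, so that $E_{th}<E(q)<E_0$. For such energies, the number of critical points with $H\le-NE$, divided by its mean, tends to one in probability [22]. By Cauchy–Schwarz in the Kac–Rice formula, the points in our window that are not good have exponentially smaller mean number. So with high $\gamma$-probability the good bands have total weight at least $e^{N[\xi(1)/2-G(q)]-o(N)}$.

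Suppose that the Gibbs weight of $\mathcal A_N$ is below $e^{-N[G(q)+\epsilon]}$ on a set $\mathcal J_N$ of couplings with non-vanishing probability. We may assume that the preceding estimates hold on $\mathcal J_N$. Then $\mathbb E[\rho\mathbf 1_{\mathcal J_N}]\ge e^{-NG(q)-o(N)}$. Repeating the proof of (29) with $\rho\mathbf 1_{\mathcal J_N}$ gives $\mathbb P(\mathcal A_N\cap\mathcal J_N)\ge e^{-NG(q)-o(N)}$, which contradicts the definition of $\mathcal J_N$. Letting $q\downarrow q_*$ proves the first statement on fixed samples.

Now let $T>T_{BBM}$. Suppose that with non-vanishing $\gamma$-probability some $\tau(J)$ has $\mathcal M_{t_N}\ge a>0$. Condition $\gamma$ on this event and on $\Omega_N$, and run the dynamics from $\tau(J)$ for time 2. By (T2), the law of $(J,\sigma_2)$ has density at most $e^{MN}$ with respect to $\mathbb P$ for some $M$. By Jensen's inequality its mean memory is at least $a-o(1)$.

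Facts (A) and (C) then give an approximate TAP solution with $q\ge a$, with $\gamma$-probability at least $e^{-o(N)}$. But $z(q)\le T_{RS}/T$, so (16) gives $E(q)>E_0$. By Gaussian concentration of the ground state energy, this has exponentially small probability. The contradiction proves the second statement.

### The potential of a trapped configuration

We prove (15). Take $q$ slightly above $q_*$ and work under $\mathbb Q_\tau$. In a pure model $\xi'(s)^2/\xi'(q)=\xi'(x)$. The configurations with given $(s,p)$ form a sphere whose centre has squared norm $n=x+(p-s)^2/(1-q)$. By (T3), for every $Q\in[n,1)$ the exponent of their weight is at most
$$\Xi(s,p,Q)=\mu(s,p)+\tfrac12\Big[\xi(1)-\xi(Q)-(1-Q)\xi'(x)+\frac{Q-n}{1-Q}+\log(1-Q)\Big].$$
At $(s,p)=(q,q)$ the exponent equals $F(q)$. We use two identities:
$$2\partial_Q\Xi=\xi'(x)-\xi'(Q)+\frac{Q-n}{(1-Q)^2}, \tag{30}$$
$$\begin{aligned}\Xi(s,p,n)={}&F(s)+[\xi(p)-\xi(s)-(p-s)\xi'(s)]\\&-\tfrac12[\xi(n)-\xi(x)-(n-x)\xi'(x)]+\tfrac12\log\frac{1-n}{1-x}.\end{aligned} \tag{31}$$
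To second order around $(q,q)$, expression (31) equals
$$F(q)-\frac{\Lambda}{2q}(s-q)^2-\frac{\phi'(q)}2(p-s)^2,$$
so it has a strict local maximum there. We now show that on the slice $p=q$ the optimized bound is below $F(q)$ for every $s\ne q$, provided $(T,q)$ is close to $(T_d,q_d)$. On this slice $n\le1$ forces $s>-q$.

*The case $s>q$.* Here $z(x)<z(q)<1$, and
$$\frac{dF}{dx}=-\frac{[z(q)-z(x)]\,[1/z(q)-z(x)]}{2(1-x)}<0.$$
The other terms of (31) add up to at most $(s-q)^2[z(q)z(x)-1]/[2(1-q)(1-x)]$, which is negative.

*The case $s=q-h$ with $h>0$ small.* Choose $Q=q-h/2$. Then $\Xi-F(q)=a_2h^2+a_3h^3+O(h^4)$, uniformly and with coefficients continuous in $(T,q)$. Equations (30) and (31) give
$$a_2=-\phi'(q)\Big[\frac{2-k(1-q)}{2q}-\frac1{16}\Big].$$
The bracket equals $7/16$ at $q_d$, so $a_2\le0$ nearby. At $(T_d,q_d)$, direct substitution gives
$$\Xi(s,q,q)-F(q)=-\frac q2\Big[\Big(\frac sq\Big)^{k-1}-1-(k-1)\Big(\frac sq-1\Big)\Big]^2, \tag{32}$$
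which is $O(h^4)$. At the same point, (30) evaluated at $Q=q-\theta h$ equals $(k-1)^3(1-4\theta+\frac32\theta^2)h^2+O(h^3)$. Integrating over $\theta\in[0,\frac12]$ gives $a_3=-(k-1)^3/32$. Hence $\Xi<F(q)$ for $0<h\le h_0$, with $h_0$ uniform near $(T_d,q_d)$.

*The case $-q\le s\le q-h_0$.* Choose $Q=q$. This is a valid bound even when $n>q$, because (30) is then nonpositive on $[q,n]$. By Bernoulli's inequality, (32) is strictly negative on this compact range. The sign persists near $(T_d,q_d)$.

The optimized bound is upper semicontinuous in $(s,p)$. Together with the strict local maximum at $(q,q)$, this shows that its supremum over $s$ is strictly below $F(q)$ for $p=p_1$ slightly smaller than $q$. By (T1), a finite grid of values of $s$ suffices to bound the whole slice. Hence $V(p_1|\tau)\ge V(q|\tau)+2c$ for some $c>0$, outside an event of exponentially small $\mathbb Q_\tau$-probability.

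The potential is Lipschitz in $\tau$, so we may add the inequality $V(p_1|\tau)\ge V(q|\tau)+c$ to property 4 of a good point. The argument leading to (29) shows that it holds with $\mathbb P$-probability at least $e^{-NG(q)-o(N)}$. Taking $p_2=q$ close to $q_*$ proves (15).
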